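\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}{Theorem}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\renewcommand{\O}{\mathcal O}
\newcommand{\N}{\mathcal N}
\newcommand{\ia}{\mathfrak a}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{Sup-norms in the level aspect for arbitrary quaternion orders: the exponent $1/4$}
\author{Claude}
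\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be an indefinite quaternion division algebra over $\Q$, and let $\O$ be any order of $D$, of reduced discriminant $V$. We prove that $\|\phi\|_\infty\ll V^{1/4+\eps}\|\phi\|_2$ whenever $\phi$ lies in an irreducible automorphic representation of $D^\times(\A)$ and transforms by a character of the adelic unit group of $\O$. The constant depends only on $\eps$ and the archimedean type of $\phi$. The exponent $1/4$ was known for newforms of squarefree level and trivial character, while for general orders the known exponents lay between $1/3$ and $11/24$. For minimal vectors and $p$-adic microlocal lifts of conductor $C$ we obtain $C^{1/8+\eps}$ in place of $C^{1/6+\eps}$. We also treat types of higher dimension, and prove a sharp pointwise fourth moment bound for all Gorenstein orders.
\end{abstract}

\maketitle

\section{Introduction}

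\subsection{Background}
Let $D$ be an indefinite quaternion division algebra over $\Q$. An order $\O$ of $D$ has a \emph{level} $N$, its index in a maximal order, and a reduced discriminant $V=N\disc(D)$. Put $K_\O=\prod_p\O_p^\times$. We study vectors $\phi$ in irreducible unitary automorphic representations $\pi$ of $D^\times(\A)$. All $L^2$-norms refer to probability measures. In this introduction $\phi$ has a fixed weight and a bounded Casimir eigenvalue.

If $\phi$ generates the representation $\rho$ of $K_\O$, the trivial bound for $\|\phi\|_\infty/\|\phi\|_2$ is $V^{1/2+\eps}\dim(\rho)^{1/2}$. For newforms on Eichler orders it was improved by Templier \cite{Tem} and Marshall \cite{Mar}. Saha \cite[Theorem 1]{Saha} was the first to handle arbitrary orders. He proved
\begin{equation}\label{e:saha}
\|\phi\|_\infty\ll_{D,\eps}N^\eps\min\bigl(\max(N^{1/3},N_1^{1/2}),N^{11/24}\bigr)\dim(\rho)^{1/2}\|\phi\|_2,
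\end{equation}
where $N_1$ is the least positive integer with $N\mid N_1^2$.

Later progress has concentrated on newforms with trivial character. For Eichler orders of level $p^n$, with $p$ odd and fixed, Hu and Saha \cite{HS} reached the exponent $5/24$; see Assing and Toma \cite{AT} for the split case. For Eichler orders of squarefree level, Khayutin, Nelson and Steiner \cite{KNS} proved the bound $V^{1/4+\eps}$, uniformly in $D$, by estimating a fourth moment. Steiner \cite{St3} then made the dependence on the eigenvalue polynomial. For general orders and characters we know of no improvement of the exponents in \eqref{e:saha}.

\subsection{The main result}
We show that the exponent $1/4$ requires no hypothesis on the order or the character, and that $\phi$ need not be new.

\medskip
\textbf{Theorem A.} (see Theorem \ref{t:main}) \emph{Let $\O$ be any order of $D$, of reduced discriminant $V$. If $K_\O$ acts on $\phi$ by a character, then}
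\[
\|\phi\|_\infty\ll_\eps V^{1/4+\eps}\|\phi\|_2 .
\]
\emph{More generally, if $\phi$ generates the representation $\rho$ of $K_\O$, then}
\[
\|\phi\|_\infty\ll_\eps (V\dim\rho)^\eps\min\bigl(V^{1/3},(V\dim\rho)^{1/4}\bigr)\dim(\rho)^{1/2}\|\phi\|_2 .
\]
\emph{The implied constants do not depend on $D$.}
\medskip

Up to the factor $\dim(\rho)^\eps$, this contains \eqref{e:saha}. It saves a power of $N$ over \eqref{e:saha} as soon as $\dim\rho\le N^{1/3-\eta}$ or $N_1\ge N^{2/3+\eta}$ for some $\eta>0$. For Gorenstein orders, a class that includes all Eichler and Bass orders, we also prove
\[
\sum_\phi|\phi(g)|^4\ll_\eps V^{1+\eps}
\]
at every point $g$, where $\phi$ runs over an orthonormal set of eigenforms with a given character (Theorem \ref{t:moment}). The exponent in this moment bound is optimal.

\subsection{A classical reformulation}
Let $\Gamma_0^D(N)$ be the group of norm one units in an Eichler order of level $N$. Let $f$ be a Maass form on $\Gamma_0^D(N)\backslash\mathbb H$, with any nebentypus modulo $N$, that is an eigenfunction of the good Hecke operators. Theorem A says that $\|f\|_\infty\ll_\eps(N\disc D)^{1/4+\eps}\|f\|_2$ for every $N$. Thus it removes three hypotheses from the compact case of \cite[Theorem 1.2]{KNS}: squarefree level, trivial character and newness.

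\subsection{The local bound and application to minimal vectors}
Suppose that $\pi$ has trivial central character and is one-dimensional at the primes dividing $\disc(D)$. Suppose also that its conductor $C$ away from these primes is the fourth power of an odd integer. The local bound is then $C^{1/4+\eps}$.

\medskip
\textbf{Theorem B.} \emph{Let $\phi\in\pi$ be a minimal vector \cite{HNS} or a $p$-adic microlocal lift \cite{Nel} at each prime dividing $C$, and spherical at the other primes. Then}
\[
\|\phi\|_\infty\ll_{D,\eps}C^{1/8+\eps}\|\phi\|_2 .
\]

Indeed, such a form transforms by a character of $K_\O$ for an order of level $C^{1/2}$ (see \cite[\S\S3.4--3.5]{Saha}), so Theorem A applies. The previous exponent was $1/6$ \cite[Theorem B]{Saha}. The exponent $1/8$ is the true one for minimal vectors on $\GL_2$ \cite{HNS}. The proof there uses a Whittaker expansion, which is not available on $D^\times$.

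\subsection{Key ideas}
We realize a fourth moment as the $L^2$-norm of a theta function. This strategy is due to Steiner \cite{St1}, Khayutin--Steiner \cite{KS} and Khayutin--Nelson--Steiner \cite{KNS}. From \cite{KNS} we also borrow the ideas of subtracting the theta functions at two points and of sorting pairs of quaternions by their traces. Our use of Gram determinants to control successive minima follows \cite{BM,KNS}. Three further ingredients are needed for general orders.

The first is the choice of order. Among the orders whose units act on $\phi$ by a character, we take one of least discriminant. We show that its character is then, in effect, defined modulo the level of the norm form (Proposition \ref{p:adapted}). If it were not, an intertwining argument in the spirit of Howe's orbit method \cite{Howe} would produce an order of smaller discriminant.

The second is the theta function. The order has a natural finite commutative quotient $A$, and we use the $\C[A]$-valued theta function for $\SL_2(\Z)$. The character enters only through an orthogonal projection of $\C[A]$. We recover the spectral side from long horocycles and Rankin--Selberg theory, so no ramified Whittaker function has to be computed.

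The third is the count. We must count pairs of quaternions of equal norm, weighted by the order of a stabilizer in $A^\times$. These weights can be large, and Proposition \ref{p:count} shows that large weights are correspondingly rare. Our estimates involve only the elementary divisors of the norm form. They are therefore uniform over a genus, and we do not need the balanced representatives of \cite{Saha}.

\subsection{Additional remarks}
We do not determine the best exponent in Theorem A. It is at least $1/6$. To see this, fix an infinite-dimensional $\pi$ with a vector fixed by the units of a maximal order $\O^{\max}$. For $p\nmid\disc(D)$ the order $\Z+p\O^{\max}$ has level $p^3$, and its fixed vectors of a given weight form a space of dimension $p+1$. Some unit vector in this space has sup-norm at least $\sqrt{p+1}$. On the other hand, exponents below $1/4$ lead to subconvexity for central $L$-values; see \cite{HS}.

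One would also like the bound $V^{1/4+\eps}\dim(\rho)^{1/2+\eps}$ for all $\rho$. We obtain it only under a lower bound for Hecke eigenvalues (Remark \ref{r:cond}). Finally, the constants in the bounds with exponent $1/4$ are ineffective, because Siegel's theorem is used for dihedral forms.

\section{A counting problem for lattices}\label{s:count}

\subsection{Lattices of pure quaternions}\label{s:lattices}
Let $D^0$ be the space of quaternions of trace zero. Put $x\cdot y=\frac12\tr(x\bar y)$, so that $x\cdot x=\nr(x)$. For $x,y\in D^0$ put $x\times y=\frac12(xy-yx)$. Then
\[
xy=-x\cdot y+x\times y\qquad(x,y\in D^0).
\]
The triple product $x\cdot(y\times z)$ is alternating, and its square is the Gram determinant of $x,y,z$.

Let $L\subset D^0$ be a lattice of rank three, with dual $L^\vee$. Let $d_1\mid d_2\mid d_3$ be the elementary divisors of its Gram matrix, and put $\Delta=\sqrt{d_1d_2d_3}$. We write $d_i(L)$ and $\Delta(L)$ when necessary. The number $d_1$ generates $L\cdot L$. We have $qL^\vee\subseteq L$ if and only if $d_3\mid q$, so $d_3(L)$ divides $d_3(M)$ for every sublattice $M$. Since every element of $\bigwedge^2L$ is decomposable,
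\begin{equation}\label{e:cross}
\{x\times y:x,y\in L\}=\Delta L^\vee .
\end{equation}

We call $L$ \emph{closed} if $d_3\mid\Delta$. In that case $d_1=\Delta^2/d_2d_3$ is an integer. So by \eqref{e:cross}, $L$ is closed exactly when
\[
\O_L=\Z\oplus L
\]
is an order. Its reduced discriminant is $4\Delta$. Note that $r^{-1}L$ is closed if and only if $rd_3\mid\Delta$. For closed $L$ and $d_3\mid q$, put
\[
\ia_L(q)=q\Z\oplus qL^\vee .
\]
This is $q$ times the dual of $\O_L$, so it is a two-sided ideal of $\O_L$. By \eqref{e:cross}, the quotient is commutative if $q\mid\Delta$. All of this applies equally to $\Z_p$-lattices, with $d_i$ and $\Delta$ powers of $p$.

An arbitrary order $\O$ of reduced discriminant $V$ gives a closed lattice
\begin{equation}\label{e:LO}
L=\{x-\bar x:x\in\O\},\qquad \O_L=\Z+2\O,\qquad\Delta(L)=2V .
\end{equation}

\subsection{Vectors and pairs of vectors}
Given any isomorphism $D\otimes\R\cong M_2(\R)$, put $|x|^2=\frac12\tr(xx^t)$. There is an orthonormal basis, consisting of $1$ and three pure quaternions, in which $\nr$ is diagonal with entries $\pm1$. The constants in this section depend neither on the isomorphism nor on $D$.

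\begin{lemma}\label{l:ternary}
Let $M\subset D^0$ be a lattice with $M\cdot M\subseteq\Z$ and invariants $d_i$, $\Delta$. For $X\ge1$ put
\[
W=1+\frac X{\sqrt{d_3}},\qquad E=\min\Bigl(\frac X{\sqrt{d_1}}+\frac{X^2}{\sqrt{d_1d_2}},\ \frac{X^2}{d_1}\Bigr).
\]
The number of non-zero $\beta\in M$ with $|\beta|\le X$ is $\ll WE$. The number of pairs of such vectors with equal reduced norms is $\ll_\eps W^2(d_3X)^\eps E$.
\end{lemma}

\begin{proof}
If any such $\beta$ exists then $X^2\ge d_1$. So it suffices to prove the bounds with the first expression in the minimum.

Since $\nr$ is anisotropic over $\Q$, the Gram determinant of $r$ independent vectors of $M$ is a \emph{non-zero} multiple of $d_1\cdots d_r$. Hence the successive minima satisfy $\mu_1\cdots\mu_r\gg\sqrt{d_1\cdots d_r}$. The standard bound $\ll\prod_i(1+X/\mu_i)$ for the number of lattice points now gives the first assertion. It also shows that there are
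\begin{equation}\label{e:prim}
\ll1+WX^2/\sqrt{d_1d_2}
\end{equation}
primitive vectors of length at most $X$, because there are at most two if $X<\mu_2$.

For the second assertion we may assume $\beta_1\ne\pm\beta_2$. Then $\beta_1+\beta_2$ and $\beta_1-\beta_2$ are, in some order, multiples of primitive vectors $x,y$ with $x\cdot y=0$. Restrict to dyadic ranges $|x|\asymp X_1$ and $|y|\asymp X_2$, where $1\le X_1\le X_2\ll X$. Each $(x,y)$ accounts for $\ll X^2/X_1X_2$ pairs. So it suffices to show that the number of $(x,y)$ is
\begin{equation}\label{e:xy}
\ll W^2d_3^\eps X_1X_2/\sqrt{d_1d_2}.
\end{equation}
As $x$ and $y$ are independent, we may assume $X_1X_2\gg\sqrt{d_1d_2}$.

Write $x\cdot M=b(x)\Z$ with $b(x)>0$. The plane lattice $x^\perp\cap M$ has covolume $\Delta|x|/b(x)$. So for given $x$ there are
\[
\ll1+\frac{X_2^2\,b(x)}{\Delta X_1}
\]
primitive vectors $y$. By \eqref{e:prim}, the term $1$ contributes at most \eqref{e:xy}. Since $x$ is primitive, $b(x)$ divides $d_3$. The vectors with $b(x)=b$ lie in $M\cap bM^\vee$, whose first elementary divisor is a multiple of $b$. By the first assertion there are $\ll WX_1^2/b$ of them. The second term therefore contributes $\ll Wd_3^\eps X_1X_2^2/\Delta$, which is again bounded by \eqref{e:xy}.
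\end{proof}

\subsection{The main counting result}\label{s:maincount}
Throughout the paper $c=6^9$. This constant absorbs the irregularities at $2$ and $3$. Let $L$ be a lattice such that
\begin{equation}\label{e:Q}
Q:=c\,d_3(L)\quad\text{divides}\quad\Delta=\Delta(L).
\end{equation}
Then $L$ is closed, $c\mid d_1$, and $Q\le\Delta\le Q^{3/2}$. Consider the commutative ring
\[
A=\O_L/\ia_L(Q)=\Z/Q\Z\oplus A_0,\qquad A_0=L/QL^\vee .
\]
Its multiplication is given by
\begin{equation}\label{e:mult}
(s+w)(t+\beta)=(st-w\cdot\beta)+(s\beta+tw).
\end{equation}
The dot product is a perfect pairing $A_0\times A_0\to\Z/Q\Z$. Since $A_0\cong\bigoplus_i\Z/(Q/d_i)\Z$ and $Q/d_3=c$, we have
\begin{equation}\label{e:A0}
|A_0|=Q^3/\Delta^2,\qquad [A_0:eA_0]\le ce^2\quad(e\ge1).
\end{equation}
Let $H\subseteq A^\times$ be the image of the group of norm one elements of $\prod_{p\mid Q}\O_{L,p}$. We count triples $(\gamma_1,\gamma_2,u)\in\O_L\times\O_L\times H$ with
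\begin{equation}\label{e:triples}
|\gamma_1|,|\gamma_2|\le X,\qquad\nr(\gamma_1)=\nr(\gamma_2),\qquad\gamma_1=u\gamma_2\ \text{ in }A .
\end{equation}
Let $\N(X)$ be the number of triples with $\gamma_1,\gamma_2\notin\Z$, and $\N_0(X)$ the number with $\gamma_1,\gamma_2\in\Z\setminus\{0\}$.

\begin{proposition}\label{p:count}
For $X\ge1$ and $Y=X/\sqrt Q$ we have
\[
\N(X)\ll_\eps Q^\eps(1+Y)^{O(1)}\,\frac{X^2Q}\Delta,\qquad\N_0(X)\ll_\eps Q^\eps X^2 .
\]
\end{proposition}

\begin{proof}
We write $\preceq$ for an inequality up to a factor $O_\eps(Q^\eps(1+Y)^{O(1)})$.

\emph{Stabilizers.} For $\gamma=t+\beta\in A$ put $B(\gamma)=tA_0+\Z\beta$. By \eqref{e:mult}, its orthogonal complement is $\{w\in A_0:w\gamma=0\}$. In particular $B(u\gamma)=B(\gamma)$ for $u\in H$. We claim that
\begin{equation}\label{e:stab}
\#\{u\in H:u\gamma=\gamma\}\ll Q^\eps[A_0:B(\gamma)].
\end{equation}
If $u=s+w$ fixes $\gamma$, then so does $u^{-1}=s-w$, whence $2w\in B(\gamma)^\perp$. We now argue one prime at a time. For odd $p$, choose a sign such that $1\pm s$ is a unit. Then $u=\pm(1+w')/(1-w')$ with $w'=\pm w/(1\pm s)\in B(\gamma)^\perp$, so $u$ is determined by $w'$ and the sign. For $p=2$, there are at most $8$ values of $w$ for each value of $2w$. As $s^2=1-\nr(w)$ is odd, there are at most $4$ values of $s$ for each $w$. This proves \eqref{e:stab}. Together with \eqref{e:A0} it gives
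\[
\N_0(X)\ll Q^\eps\sum_{1\le t\le X}\gcd(t,Q)^2\ll Q^{2\eps}X^2 .
\]

\emph{Vectors in a subgroup.} Let $C$ be a subgroup of $A_0$, and let $M\subseteq L$ be its preimage. Then $Q/c\le d_3(M)\le Q^2$. Since $M\cap QM^\vee$ contains $QL^\vee$,
\[
\max\Bigl(\frac Q{d_1(M)},\frac{Q^2}{d_1(M)d_2(M)}\Bigr)\le\prod_i\frac Q{\gcd(Q,d_i(M))}=[M:M\cap QM^\vee]\le|C| .
\]
Hence both counts in Lemma \ref{l:ternary}, for this lattice $M$, are
\begin{equation}\label{e:sub}
\preceq Y|C|^{1/2}.
\end{equation}

\emph{Sorting the triples.} Take a triple counted by $\N(X)$, and write $\gamma_i=t_i+\beta_i$. The vectors $\beta_i\in L$ are non-zero. Put $B=B(\gamma_1)=B(\gamma_2)$. Let $e$ be the exponent of $A_0/B$, and let $h=[B:eA_0]$. Then $e$ divides $t_1$ and $t_2$, so each $\beta_i$ generates $B/eA_0$. Both $e$ and $h$ divide $Q$, and we may fix them at the cost of $Q^\eps$. The $\beta_i$ then reduce into the subgroup
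\[
C=\{w\in A_0:hw\in eA_0\},\qquad|C|\le ch^2|eA_0| .
\]
By \eqref{e:stab}, each pair $(\gamma_1,\gamma_2)$ occurs in $\preceq|A_0|/(h|eA_0|)$ triples. There are three cases.

\emph{Case 1: $t_1=\pm t_2\ne0$.} There are $\ll X/e$ choices for $(t_1,t_2)$. Since $\nr(\beta_1)=\nr(\beta_2)$, there are $\preceq Yh|eA_0|^{1/2}$ choices for $(\beta_1,\beta_2)$, by \eqref{e:sub}. Using \eqref{e:A0}, the contribution is
\begin{equation}\label{e:case1}
\preceq\frac Xe\cdot\frac{Y|A_0|}{|eA_0|^{1/2}}\ll XY|A_0|^{1/2}=\frac{X^2Q}\Delta .
\end{equation}

\emph{Case 2: $t_1\ne\pm t_2$.} Here $e\le X$. As $t_1^2-t_2^2=\nr(\beta_2)-\nr(\beta_1)$ is non-zero, there are $\preceq1$ choices for $(t_1,t_2)$ once the $\beta_i$ are given. There are $\preceq Yh|eA_0|^{1/2}$ choices for $\beta_1$. Write $u=s+w$. By \eqref{e:mult} we have $\beta_1\equiv s\beta_2$ and $\beta_2\equiv s\beta_1$ modulo $eA_0$. Hence $s^2\equiv1\pmod h$, and $\beta_2$ lies in one of $\preceq1$ cosets of $eA_0$ determined by $\beta_1$. By \eqref{e:sub}, each coset gives $\preceq1+Y|eA_0|^{1/2}$ choices for $\beta_2$. The contribution is
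\[
\preceq\frac{Y|A_0|}{|eA_0|^{1/2}}+Y^2|A_0| .
\]
The first term is covered by \eqref{e:case1}, since $e\le X$. The second is $X^2Q^2/\Delta^2\le X^2Q/\Delta$.

\emph{Case 3: $t_1=t_2=0$.} Now each $\beta_i$ generates $B$. Fix $b=|B|$, which divides $Q$. Both $\beta_i$ lie in $L\cap(Q/b)L^\vee$, whose first elementary divisor is a multiple of $Q/b$. By Lemma \ref{l:ternary} there are $\preceq X^2b/Q$ pairs, and each occurs in $\preceq|A_0|/b$ triples. The contribution is $\preceq Y^2|A_0|$, as in Case 2.
\end{proof}

\section{The main result: statement and local preparations}

\subsection{Basic notations}
Put $G=D^\times$ and fix an isomorphism $D\otimes\R\cong M_2(\R)$. Twisting by a unitary character of the reduced norm does not change $|\phi|$. We therefore assume that all automorphic representations $\pi$ occur in the $L^2$-space of the compact quotient
\[
[G]=G(\Q)\R_{>0}\backslash G(\A),
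\]
which carries its probability measure. Each $\pi$ occurs once. The \emph{weight} of a vector refers to the action of $\SO(2)$, and each weight occurs at most once in $\pi_\infty$. We write $\nu_\pi$ for the Casimir eigenvalue, normalized to be the Laplace eigenvalue in weight zero. For an order $\O$ and $g\in G(\A)$, the order with localizations $g_p\O_pg_p^{-1}$ is denoted by ${}^g\O$, and similarly for lattices.

Fix $k\in\Z$ and $\nu>0$. \emph{From now on implied constants may depend on $k$, $\nu$ and $\eps$, and on nothing else.}

\subsection{Statement of the main results}

\begin{theorem}\label{t:main}
Let $\O$ be an order of reduced discriminant $V$. Let $\pi$ be irreducible with $|\nu_\pi|\le\nu$, let $\phi\in\pi$ be an automorphic form of weight $k$, and let $\rho$ be the representation of $K_\O$ generated by $\phi$. Then
\[
\|\phi\|_\infty\ll(V\dim\rho)^\eps\min\bigl(V^{1/3},(V\dim\rho)^{1/4}\bigr)\dim(\rho)^{1/2}\|\phi\|_2 .
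\]
\end{theorem}

Given $\O$ and a character $\chi$ of $K_\O$, let $\phi_1,\dots,\phi_{m_\pi}$ be an orthonormal basis for the vectors of weight $k$ in $\pi$ on which $K_\O$ acts by $\chi$. Put
\[
a_\pi(g)=\sum_{i=1}^{m_\pi}|\phi_i(g)|^2 .
\]
Let $\Pi$ be the set of infinite-dimensional $\pi$ with $|\nu_\pi|\le\nu$.

\begin{theorem}\label{t:moment}
If $\O$ is Gorenstein, then $\sum_{\pi\in\Pi}a_\pi(g)^2\ll V^{1+\eps}$ for every $\chi$ and every $g\in G(\A)$.
\end{theorem}

The average of the left side over $g$ is at least $\sum_\pi m_\pi$. For trivial $\chi$, $k=12$ and $\nu$ large, this is $\gg V^{1-\eps}$ by Riemann--Roch. So the exponent cannot be lowered.

The rest of this section contains the local results needed for the proofs.

\subsection{Characters of unit groups}
Let $L\subset D_p^0$ be a closed $\Z_p$-lattice. For $d_3\mid q$ define the normal subgroup
\[
Z_L(q)=\{u\in1+\ia_L(q):\nr(u)=1\}\subseteq\O_L^\times .
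\]

\begin{lemma}\label{l:comm}
Every character $\chi$ of $\O_L^\times$ is trivial on $Z_L(6^3\Delta)$.
\end{lemma}

\begin{proof}
For $x,y\in L$ and $\beta=x\times y$ we have the identity
\begin{equation}\label{e:identity}
(1+y-\beta)(1+\beta)(1+x)=(1-\beta)(1+x)(1+y-\beta).
\end{equation}
To check it, put $z=y-\beta$ and $b=\beta(1+x)$, and note that $b=x\times z$. The difference of the two sides is $2b-2x\times z-2z\cdot b=0$.

If $p\ge5$ and $\Delta=1$, then $\O_L\cong M_2(\Z_p)$, and the lemma holds because $\SL_2(\Z_p)$ is perfect. Otherwise let $u=s+w\in Z_L(6^3\Delta)$. Then $1+s\in2\Z_p^\times$, and $u=(1+\beta)/(1-\beta)$ with $\beta=w/(1+s)$. Here $p\mid\nr(\beta)$, so $1\pm\beta$ are units. By \eqref{e:identity} it suffices to write $\beta=x\times y$ with $x,y\in L$ such that $1+\nr(x)$ and $1+\nr(y)$ are units.

For $p\le3$ we have $\beta\in p^2\Delta L^\vee$, so by \eqref{e:cross} we can take $x,y\in pL$. For $p\ge5$, start from any $x,y\in L$ with $x\times y=\beta$. Their Gram determinant $\nr(\beta)$ is divisible by $p$, so after a substitution in $\SL_2(\Z_p)$ we have $p\mid\nr(x)$. One of the pairs $(x,y)$ and $(x/2,2y)$ now works.
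\end{proof}

We shall use the exponential map. Put $p_*=p$ for $p\ge5$, and $p_*=p^2$ for $p\le3$. Let $r$ be a power of $p$ divisible by $p_*$. The usual power series show that $\exp$ maps $rL$ bijectively onto the norm one elements of $1+r\O_L$, and that $\O_{rL}^\times=\Z_p^\times\exp(rL)$. They also show, for $x\in rL$, that $\exp(x)\in1+x\O_L$ and that the pure part of $\exp(x)$ is a unit multiple of $x$. In particular
\begin{equation}\label{e:Zexp}
Z_L(rq)=\exp(rqL^\vee)\qquad(d_3\mid q).
\end{equation}
For $x,y\in rL$, the term of degree $n$ in $\exp(x)\exp(y)-\exp(x+y)$ lies in $\frac{r^n}{n!}\ia_L(\Delta)$, because $\O_L/\ia_L(\Delta)$ is commutative. It vanishes for $n\le1$ and equals $x\times y$ for $n=2$. Hence
\begin{align}
\exp(x)\exp(y)&\equiv\exp(x+y)&&\bmod\ia_L(r^2\Delta),\label{e:exp2}\\
\exp(x)\exp(y)&\equiv\exp(x+y)+x\times y&&\bmod\ia_L(r^3\Delta)\quad\text{if }p\ge5.\label{e:exp3}
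\end{align}
Fix a character $\psi$ of $\Q_p$ with kernel $\Z_p$.

\subsection{A result on adapted orders}
The next lemma says that an eigenvector for a very ramified character is automatically an eigenvector for a larger order.

\begin{lemma}\label{l:enlarge}
Let $r$ be a power of $p$ divisible by $p_*$, and let $M$ be a $\Z_p$-lattice such that $r^{-1}M$ is closed. Let $\chi$ be a character of $\O_M^\times$, and suppose that $\chi(\exp x)=\psi(\xi\cdot x)$ for all $x\in M$, where $\xi\in D_p^0$. Let $q$ be the order of $\xi$ modulo $M$, and assume that $2r\,d_3(M)$ divides $q$ in $\Z_p$.

Then there is a closed lattice $M'\supset M$ of index $r$ such that, in each irreducible unitary representation $\pi_p$ of $D_p^\times$, the group $\O_{M'}^\times$ acts on the $\chi$-eigenspace by a character.
\end{lemma}

\begin{proof}
Put $\O_1=\O_{r^{-1}M}$, $\eta=(q/r)\xi\in\O_1$ and $M'=M+\Z_p\eta$. Then $[M':M]=r$, and $\O_{M'}=\Z_p[\eta]+r\O_1$ is an order. Its unit group is $U=\Z_p[\eta]^\times(1+r\O_1)$. The abelian group $\Z_p[\eta]^\times$ normalizes $M$ and commutes with $\xi$, so it fixes $\chi$. The $\chi$-eigenspace is therefore a sum of eigenspaces for $U$. Let $v_1,v_2$ be eigenvectors in it, with characters $\chi_1,\chi_2$. We must show that $\chi_1=\chi_2$.

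Choose $g$ with $\langle\pi_p(g)v_1,v_2\rangle\ne0$. Then
\begin{equation}\label{e:intertwine}
\chi_1(y)=\chi_2(gyg^{-1})\qquad(y\in U\cap g^{-1}Ug).
\end{equation}
Taking $y=\exp(x)$ with $x\in M\cap g^{-1}Mg$, we find that $\xi-g^{-1}\xi g\in M^\vee+g^{-1}M^\vee g$. So there are $\xi_1,\xi_2\in\xi+M^\vee$ with $\xi_2=g\xi_1g^{-1}$. These have the same norm, whence
\begin{equation}\label{e:casimir}
2\,\xi_1\cdot(\xi_2-\xi_1)=-\nr(\xi_2-\xi_1)\in d_3(M)^{-1}\Z_p .
\end{equation}
The elements $\eta_i=(q/r)\xi_i$ lie in $\eta+M$. Given $y=a+b\eta\in\Z_p[\eta]^\times$, put $y_i=a+b\eta_i\in y(1+r\O_1)$. Then $y_2=gy_1g^{-1}$, so $y_2y_1^{-1}=\exp(x)$ for some $x\in M$. This $x$ is a unit multiple of the pure part of $y_2\bar y_1$, which is
\[
ab(\eta_2-\eta_1)-b^2\,\eta_2\times\eta_1 .
\]
The second term is orthogonal to $\xi_1$. So \eqref{e:casimir} gives $\xi_1\cdot x\in\frac q{2rd_3(M)}\Z_p\subseteq\Z_p$, and hence $\chi(y_2y_1^{-1})=1$. By \eqref{e:intertwine}, $\chi_1(y_1)=\chi_2(y_2)=\chi_2(y_1)$. As $\chi_1$ and $\chi_2$ agree on $1+r\O_1$, we conclude that $\chi_1(y)=\chi_2(y)$.
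\end{proof}

\begin{definition}
Let $L\subset D^0$ be a lattice satisfying \eqref{e:Q}, and let $\chi$ be a character of $K_{\O_L}$. The pair $(L,\chi)$ is \emph{adapted} if $\chi$ is trivial on $Z_{L_p}(Q)$ for every prime $p$.
\end{definition}

\begin{proposition}\label{p:adapted}
Let $\O$ be an order of reduced discriminant $V$, and let $\chi$ be a character of $K_\O$.
\begin{enumerate}
\item If $K_\O$ acts on $\phi\in\pi$ by $\chi$, there is an adapted pair $(L',\chi')$ with $\Delta(L')\ll V$ such that $K_{\O_{L'}}$ acts on $\phi$ by $\chi'$.
\item If $\O$ is Gorenstein, there is a lattice $L'\subset\O$ with $d_3(L')\asymp\Delta(L')\asymp V$ such that $(L',\chi)$ is adapted.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $L$ is closed and that a character of $K_{\O_L}$ is
\begin{equation}\label{e:goal}
\text{trivial on }Z_{L_p}(c\,d_3(L))\text{ for all }p .
\end{equation}
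Then $L'=cL$ satisfies \eqref{e:Q} with $Q=c^3d_3(L)$, and $\ia_{L'}(Q)\subseteq\ia_L(c\,d_3(L))$. So the restriction of the character gives an adapted pair. It remains to arrange \eqref{e:goal}.

For (2), take $L$ as in \eqref{e:LO}. Then $L^\vee$ is the trace zero part of the codifferent of $\O$. The Gorenstein property means that $V\nr$ is a primitive integral form on this lattice \cite[Chapters 22 and 24]{Voi}. Hence $V\mid d_3\mid\Delta=2V$, and Lemma \ref{l:comm} gives \eqref{e:goal}.

For (1), choose at each $p$ a closed lattice $L_p$ such that $\phi$ is an eigenvector of $\O_{L_p}^\times$ and $\Delta(L_p)$ is as small as possible. For $p\nmid2V$ we keep the lattice \eqref{e:LO}. This defines a global lattice with $\Delta\mid2V$. We verify \eqref{e:goal} at $p$, dropping the subscript and writing $\chi$ for the new character.

Let $p\ge5$. If $d_3=\Delta$, use Lemma \ref{l:comm}. Otherwise $p^{-1}L$ is closed. Applying \eqref{e:exp3} to it, we see that $\exp(x)\exp(y)\exp(-x-y)\in Z_L(\Delta)$ for $x,y\in L$. By Lemma \ref{l:comm}, $\chi\circ\exp$ is an additive character of $L$, say $\psi(\xi\cdot x)$. By minimality and Lemma \ref{l:enlarge} with $r=p$, we have $d_3\xi\in L$. An element of $Z_L(d_3)$ lies in $1+p\O_{p^{-1}L}$, so it equals $\exp(x)$ with $x\in d_3L^\vee$. Hence $\chi$ is trivial on it.

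Let $p\le3$. If $\Delta\mid p^4d_3$, use Lemma \ref{l:comm}. Otherwise $p^{-5}L$ is closed. Put $M=p^2L$ and $r=p^7$. By \eqref{e:exp2} and Lemma \ref{l:comm}, $\chi(\exp x)=\psi(\xi\cdot x)$ on $M$ for some $\xi$. Since $\Delta(M)/r<\Delta(L)$, minimality and Lemma \ref{l:enlarge} force $r\,d_3(M)\xi\in M$, that is, $p^9d_3\xi\in L$. By \eqref{e:Zexp}, $\chi$ is trivial on $Z_L(p^9d_3)$.
\end{proof}

\subsection{Multiplicities and types of higher dimension}

\begin{lemma}\label{l:mult}
For an adapted pair $(L,\chi)$ and any $\pi$ we have $m_\pi\ll Q^{1/2+\eps}$.
\end{lemma}

\begin{proof}
The local multiplicities are at most $1$ at infinity and at the primes $p\nmid Q$, where $\O_{L,p}\cong M_2(\Z_p)$. Let $p\mid Q$. A Jordan splitting gives orthogonal vectors $x_1,x_2\in L_p$ with $x_1^2\mid x_2^2\mid2d_3$. If one of the $x_i^2$ is a non-square in $\Q_p$, let $\beta$ be that vector. Otherwise rescale $x_1$ so that $x_1^2=x_2^2$, and take $\beta=ax_1+bx_2$ with $a,b\in\Z_p$ and $a^2+b^2$ a non-square unit. In both cases $E=\Q_p(\beta)$ is a field, and the conductor $f$ of $\Z_p[\beta]$ satisfies $f^2\mid8d_3$.

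The group $\Q_p^\times\Z_p[\beta]^\times$ has index at most $3f$ in $E^\times$, and it acts on the $\chi$-eigenspace by a character. Each character of $E^\times$ occurs at most once in $\pi_p$ \cite{Wal}. So the local multiplicity is at most $3f$. Now multiply over $p\mid Q$.
\end{proof}

For any order $\O_p$, the quotient by the radical is $\F_p$, $\F_p\times\F_p$, $\F_{p^2}$ or $M_2(\F_p)$. Hence, for additive Haar measure,
\begin{equation}\label{e:units}
\operatorname{vol}(\O_p^\times)\ge(1-p^{-1})^2\operatorname{vol}(\O_p).
\end{equation}

\begin{lemma}\label{l:depth}
Let $L$ be a closed $\Z_p$-lattice and $\rho$ an irreducible representation of $\O_L^\times$. Then $\rho$ is scalar on $\O_{p^nL}^\times$ for some $n\ge0$ with $p^n\ll\dim\rho$. The implied constant is absolute.
\end{lemma}

\begin{proof}
Put $U_i=\O_{p^iL}^\times$ and $Z_i=Z_L(p^i\Delta)$. By \eqref{e:cross} we have $[U_i,U_j]\subseteq Z_{i+j}$. Let $n$ be least such that $\rho$ is trivial on $Z_n$. By Schur's lemma, $\rho$ is scalar on $U_n$. We must show that $\dim\rho\gg p^n$. There is nothing to prove if $n=0$, or if $p\le3$ and $n\le2$.

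Suppose that $n\ge2$, and put $j=\lceil n/2\rceil$. By \eqref{e:exp2}, $\rho\circ\exp$ is a representation of the additive group $p^jL$. It is a sum of characters $\psi(\xi\cdot x)$, indexed by classes $\xi$ modulo $p^{-j}L^\vee$, and $U_0$ permutes the eigenspaces. By \eqref{e:cross} and \eqref{e:Zexp}, one of these $\xi$ has the property that the values of the alternating form $b(x,y)=\xi\cdot(x\times y)$ on $L$ generate $p^{-n}\Z_p$. In a suitable basis, $b(x,y)=p^{-n}(x_1y_2-x_2y_1)$.

If $u=s+w\in U_0$ fixes the class of $\xi$, then $u\xi-\xi u=2w\times\xi$ lies in $p^{-j}L^\vee$. Thus $2b(w,L)\subseteq p^{-j}\Z_p$, which confines $w$ to a sublattice of index $\gg p^{2(n-j)}$. By \eqref{e:units}, the orbit of $\xi$ has $\gg p^{2(n-j)}$ elements. This suffices unless $p\ge5$ and $n=2j-1$. In that case $U_{j-1}$ preserves the $\xi$-eigenspace. For $x,y\in p^{j-1}L$, \eqref{e:exp3} shows that the commutator of $\exp(x)$ and $\exp(y)$ lies in $\exp(2x\times y)Z_n$. It acts on the eigenspace by $\psi(2b(x,y))$, which has order $p$ for suitable $x,y$. Taking determinants, we see that $p$ divides the dimension of the eigenspace. So again $\dim\rho\gg p^n$.

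Finally let $n=1$ and $p\ge5$. By Lemma \ref{l:comm}, $\dim\rho>1$. If $\Delta=1$, then $\rho$ gives a non-trivial representation of $\SL_2(\F_p)$, so $\dim\rho\ge(p-1)/2$. If $p\mid\Delta$, then $U_0=TP$. Here $P=1+\operatorname{rad}\O_L$ is a normal pro-$p$ subgroup, and $T$ is the group of roots of unity in an unramified subalgebra of degree $1$ or $2$.

Suppose that $\dim\rho<p-1$. Then $\rho|_P$ is a sum of characters, which form one $T$-orbit. We claim that they are all equal. This is clear if $T$ is central. If not, then $[T:T\cap\Z_p^\times]\ge p-1$, so some non-central $t\in T$ fixes all of them. They are then trivial on $[P,t]$. They also agree on the centralizer $C_P(t)$, which commutes with $T$. As $t$ has order prime to $p$, we have $P=C_P(t)\overline{[P,t]}$, and the claim follows. So $\rho(P)$ is scalar and $\rho(U_0)$ is abelian, a contradiction.
\end{proof}

\section{Theta functions and amplification}

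\subsection{Test functions}
We fix $F\in C_c^\infty(\SL_2(\R))$, depending only on $k$ and $\nu$, with the following properties.
\begin{itemize}
\item It acts on each $\pi$ as $\widehat F(\pi)\ge0$ times the projection onto weight $k$.
\item We have $\widehat F(\pi)\ge1$ for all $\pi\in\Pi$ in which the weight $k$ occurs.
\item We have $\int F=0$, so $F$ kills the one-dimensional $\pi$.
\end{itemize}
To construct $F$, project a sufficiently concentrated bump function to weight $k$ on both sides, convolve it with its adjoint, and rescale. If $k=0$, also apply the square of the Casimir operator. This is harmless because $\nu_\pi\ge3/16$, by Selberg's bound and the Jacquet--Langlands correspondence. We extend $F$ to $\GL_2(\R)$ so that it is invariant under positive scalars and vanishes for negative determinant.

Let $L$ be a closed lattice. Give $K_{\O_L}$ volume $1$, fix a Haar measure on $\SL_2(\R)$, and let $v$ be the resulting volume of $[G]$. Eichler's volume formula \cite[Chapter 39]{Voi} and \eqref{e:units} give $v\ll\Delta^{1+\eps}$.

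Let $S$ be a finite set of primes containing those dividing $6\Delta$. Let $f$ be a locally constant function on $K_{\O_L}$ that depends only on the components in $S$, and suppose that right convolution by $f$ is an orthogonal projection. Let $a_\pi^f(g)$ be the sum of $|\phi(g)|^2$ over an orthonormal basis for the vectors of weight $k$ in $\pi$ that lie in its image. Write $\lambda_\pi(n)$ for the coefficients of $L^S(s,\pi)$. For $n$ prime to $S$, the pre-trace formula reads
\begin{equation}\label{e:pretrace}
\sum_\pi\widehat F(\pi)a_\pi^f(g)\lambda_\pi(n)=\frac v{\sqrt n}\,r_g(n),\qquad r_g(n)=\sum_{\substack{\gamma\in{}^g\O_L\\ \nr(\gamma)=n}}f(g_S^{-1}\gamma g_S)F(g_\infty^{-1}\gamma g_\infty).
\end{equation}
Since $F$ is smooth, $\sum_\pi\widehat F(\pi)a_\pi^f(g)(1+|\nu_\pi|)^B$ converges for every $B$. The lattice ${}^gL$ has the same invariants as $L$. We always apply Section \ref{s:count} to it with the norm $|\gamma|_g=|g_\infty^{-1}\gamma g_\infty|$.

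\subsection{The theta function and the fourth moment}

\begin{proposition}\label{p:moment}
Let $(L,\chi)$ be adapted, and define $a_\pi$ using $\O_L$ and $\chi$. For all $g,g'\in G(\A)$ we have
\[
\sum_{\pi\in\Pi}\bigl(a_\pi(g)-a_\pi(g')\bigr)^2\ll\Delta^{1+\eps},\qquad\sum_{\pi\in\Pi}a_\pi(g)^2\ll\frac{\Delta^{2+\eps}}Q .
\]
\end{proposition}

\begin{proof}
For $p\nmid Q$ the character $\chi_p$ factors through $\nr$. After a twist by a Hecke character of finite order, we may assume that it is trivial. Let $S$ be the set of primes dividing $Q$ and take $f=\bar\chi$, so that $a_\pi^f=a_\pi$. Since the pair is adapted, $\chi$ defines a character of the group $H$ of Section \ref{s:maincount}.

\emph{Step 1: the theta function.} Fix a non-zero real function $w\in C_c^\infty(\R_{>0})$, and put $\varphi(z)=w(\det z)F(z)$. This lies in $C_c^\infty(M_2(\R))$. Let $\omega$ be the Weil representation of $\SL_2(\R)$ attached to $(M_2(\R),\det)$. For $\sigma_{x,y}=y^{-1/2}\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)$ it satisfies
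\[
\omega(\sigma_{x,y})\varphi(z)=y\,e^{2\pi ix\det z}\varphi(\sqrt y\,z),
\]
and the Weyl element acts by the Fourier transform. Because $\int F=0$, we have $\int\varphi(z)e^{2\pi ix\det z}dz=0$ for all $x$. So $\omega(\sigma)\varphi(0)=0$ on the big Bruhat cell, and hence for all $\sigma$.

Let $(\mathbf b_\mu)_{\mu\in A}$ be the standard orthonormal basis of $\C[A]$. For $\gamma\in{}^g\O_L$, let $[\gamma]\in A$ be the class of $g_S^{-1}\gamma g_S$. Define
\[
\theta_g(\sigma)=\sum_{\gamma\in{}^g\O_L}\bigl(\omega(\sigma)\varphi\bigr)\Bigl(\frac{g_\infty^{-1}\gamma g_\infty}{\sqrt{2Q}}\Bigr)\mathbf b_{[\gamma]} .
\]
For the quadratic form $\nr/2Q$, the lattice ${}^g\ia_L(Q)$ is even and its dual is ${}^g\O_L$. Its discriminant module is therefore $(A,\nr/2Q)$, for every $g$. Poisson summation (see \cite[\S1]{Shi}) gives
\[
\theta_g(\tau\sigma)=\varrho(\tau)\theta_g(\sigma)\qquad(\tau\in\SL_2(\Z)),
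\]
where $\varrho$ is the Weil representation of this finite quadratic module. It is unitary and commutes with all isometries of $A$, in particular with multiplication by $H$. So it commutes with the orthogonal projection $P=|H|^{-1}\sum_{u\in H}\chi(u)u$ of $\C[A]$. Note that
\begin{equation}\label{e:gram}
|H|\,\langle P\mathbf b_{\mu_1},P\mathbf b_{\mu_2}\rangle=\sum_{u\in H,\ u\mu_1=\mu_2}\chi(u).
\end{equation}
It follows that
\[
\Theta(\sigma)=|H|\,\bigl\|P\bigl(\theta_g(\sigma)-\theta_{g'}(\sigma)\bigr)\bigr\|^2
\]
is a continuous function on $\SL_2(\Z)\backslash\SL_2(\R)$. It decays rapidly in the cusp, since the term $\gamma=0$ is absent. Let $I$ be its mean value. Averages of $\Theta$ over $0\le x\le1$ equal its averages over $0\le x\le2Q$. In the latter, terms with different values of $\nr(\gamma)$ are orthogonal.

\emph{Step 2: an upper bound for $I$.} The terms $\gamma\in\Z$ cancel in $\theta_g-\theta_{g'}$. We remove them, and then separate $g$ from $g'$ by the triangle inequality. We integrate over the Siegel set of all $\sigma_{x,y}\kappa$ with $0\le x\le1$, $y\ge1/2$ and $\kappa\in\SO(2)$. By orthogonality and \eqref{e:gram}, we are left with a sum over the triples \eqref{e:triples} for ${}^gL$ and for ${}^{g'}L$.

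The functions $\omega(\kappa)\varphi$ form a bounded set in the Schwartz space. So for any fixed $B$, a triple with $\max_i|\gamma_i|_g\asymp X$ contributes
\[
\ll\int_{1/2}^\infty y^2\Bigl(1+\frac{yX^2}Q\Bigr)^{-B-1}\frac{dy}{y^2}\ll\frac Q{X^2}\Bigl(1+\frac{X^2}Q\Bigr)^{-B}.
\]
We sum over dyadic $X\ge1$ and apply Proposition \ref{p:count}. This gives
\begin{equation}\label{e:upper}
I\ll Q^{2+\eps}/\Delta .
\end{equation}

\emph{Step 3: a lower bound for $I$.} Long closed horocycles equidistribute \cite{Sar}, so
\[
I=\lim_{y\to0}\int_0^1\Theta(\sigma_{x,y})\,dx .
\]
Expand the integral by orthogonality, and keep only the norms $n\ge1$ prime to $Q$. Any two elements $z_1,z_2\in\prod_{p\mid Q}\O_{L,p}$ of such a norm $n$ are units, and $z_2z_1^{-1}$ has norm one. For their classes, \eqref{e:gram} equals $\bar\chi(z_1)\chi(z_2)$. With $y=2Q/T$ we therefore get
\[
\int_0^1\Theta(\sigma_{x,y})\,dx\ge\frac{4Q^2}{T^2}\sum_{(n,Q)=1}w(n/T)^2\,|r_g(n)-r_{g'}(n)|^2 .
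\]
Put $\alpha_\pi=\widehat F(\pi)(a_\pi(g)-a_\pi(g'))$ and $w_1(t)=tw(t)^2$. By \eqref{e:pretrace}, the right side is
\begin{equation}\label{e:RS}
\frac{4Q^2}{v^2}\sum_{\pi,\pi'}\alpha_\pi\alpha_{\pi'}\cdot\frac1T\sum_{(n,Q)=1}w_1(n/T)\lambda_\pi(n)\overline{\lambda_{\pi'}(n)} .
\end{equation}

Only infinite-dimensional representations occur here. They transfer to distinct cuspidal representations of $\GL_2$, all with the same central character. By Rankin--Selberg theory, the Dirichlet series of $\lambda_\pi(n)\overline{\lambda_{\pi'}(n)}$ is $L^S(s,\pi\times\tilde\pi')/\zeta^S(2s)$. It is holomorphic for $\operatorname{Re}s>1/2$, apart from a simple pole at $s=1$ when $\pi=\pi'$. The residue there is
\[
c_\pi=\frac{L^S(1,\Ad\pi)}{\zeta^S(2)}\prod_{p\mid Q}(1-p^{-1}).
\]
Shift the contour and use the convexity bound. This shows that the normalized inner sum in \eqref{e:RS} tends to $\delta_{\pi,\pi'}c_\pi\int w_1$ as $T\to\infty$. For fixed $(L,\chi)$, it also bounds that sum by a polynomial in $|\nu_\pi|$ and $|\nu_{\pi'}|$, uniformly in $T\ge1$. By dominated convergence,
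\begin{equation}\label{e:lower}
I\gg\frac{Q^2}{v^2}\sum_\pi c_\pi\alpha_\pi^2 .
\end{equation}

It remains to bound $c_\pi$ from below. Let $\O^{\max}$ be a maximal order containing $\O_L$. Then $\ia_L(Q)\supseteq4Q\Delta\,\O^{\max}$. So for $p\mid Q$, the restriction of $\chi_p$ to $1+4Q\Delta\,\O_p^{\max}$ factors through $\nr$. Hence every $\pi$ with $m_\pi\ne0$ has a twist whose transfer to $\GL_2$ has conductor $\le\Delta^{O(1)}$. For a cuspidal representation of analytic conductor $\mathcal C$ one has $L(1,\Ad)\gg\mathcal C^{-\eps}$, by Hoffstein--Lockhart and Siegel (see \cite{HL} and \cite[\S7]{DFI}). The Euler factors at $s=1$ are uniformly bounded, so removing those in $S$ costs at most $Q^\eps$. Thus $c_\pi\gg\Delta^{-\eps}$ for $\pi\in\Pi$ with $m_\pi\ne0$. The first assertion now follows from \eqref{e:upper}, \eqref{e:lower} and $v\ll\Delta^{1+\eps}$.

For the second assertion, run the same argument with $\Theta=|H|\,\|P\theta_g\|^2$. The term $\gamma=0$ still vanishes. In Step 2 we split off the terms $\gamma\in\Z\setminus\{0\}$ by the triangle inequality, and use the bound for $\N_0(X)$. This gives $I\ll Q^{1+\eps}$ in place of \eqref{e:upper}.
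\end{proof}

\subsection{Amplification}
For types of large dimension we use the amplifier of Iwaniec--Sarnak \cite{IS}, in the form employed in \cite{BHM,Saha}. The gain over \eqref{e:saha} comes from Lemma \ref{l:ternary}.

\begin{proposition}\label{p:ampl}
Let $L$ be closed and $\pi\in\Pi$. Suppose that $\phi\in\pi$ has weight $k$ and norm $1$, and generates an irreducible representation $\rho$ of $K_{\O_L}$ of dimension $m$. Then
\[
\|\phi\|_\infty^2\ll(\Delta m)^\eps\Delta^{2/3}m .
\]
\end{proposition}

\begin{proof}
Write $\rho=\otimes_p\rho_p$. Let $S$ consist of the primes dividing $6\Delta$ and those with $\dim\rho_p>1$, so that $|S|\ll\log(2\Delta m)$. After a twist, $\rho_p$ is trivial for $p\notin S$. Take $f(u)=m\langle\phi,\pi(u)\phi\rangle$. By Schur orthogonality it gives a projection fixing $\phi$, and $|f|\le m$.

Let $\mathcal P$ be the set of primes in $[\Lambda,2\Lambda]$ outside $S$. If $\Lambda$ exceeds a large multiple of $(\Delta m)^\eps$, then $|\mathcal P|\gg\Lambda/\log\Lambda$. Since $|\lambda_\pi(\ell)|^2+|\lambda_\pi(\ell^2)|\ge1$, there is a $j\in\{1,2\}$ with $\sum_{\ell\in\mathcal P}|\lambda_\pi(\ell^j)|\gg|\mathcal P|$. Choose $x_\ell$ of modulus one with $x_\ell\lambda_\pi(\ell^j)\ge0$. All $\pi'$ contributing to \eqref{e:pretrace} have the same central character, so the Hecke relations give
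\[
\Bigl|\sum_{\ell\in\mathcal P}x_\ell\lambda_{\pi'}(\ell^j)\Bigr|^2=\sum_ny_n\lambda_{\pi'}(n)
\]
with $y_n$ independent of $\pi'$. Here $y_1\ll\Lambda$. The other $y_n$ are bounded, and are supported on $n=\ell_1\ell_2$ and $n=(\ell_1\ell_2)^j$ with $\ell_1,\ell_2\in\mathcal P$. By positivity,
\[
\Lambda^{2-\eps}|\phi(g)|^2\ll vm\sum_n\frac{|y_n|}{\sqrt n}\,\#\{\gamma\in{}^g\O_L:\nr(\gamma)=n,\ |\gamma|_g\ll\sqrt n\}.
\]

Write $\gamma=t+\beta$. Since $d_1d_2\ge\Delta$, Lemma \ref{l:ternary} shows that there are
\[
\ll X+X^2/\sqrt\Delta+X^3/\Delta
\]
vectors $\beta$ of length at most $X$, for $X\ge1$. So $n=1$ contributes $\ll\Lambda$ to the sum. For $n\asymp\Lambda^2$ there are $\ll\Lambda$ choices for $t$, and the contribution is
\begin{equation}\label{e:j1}
\ll\Lambda+\Lambda^2/\sqrt\Delta+\Lambda^3/\Delta .
\end{equation}
Finally let $n=b^2$ with $b\asymp\Lambda^2$. The terms with $\beta=0$ contribute $\ll1$. For $\beta\ne0$, the equation $(b-t)(b+t)=\nr(\beta)\ne0$ has $\ll\Lambda^\eps$ solutions. These terms contribute $\ll\Lambda^\eps(1+\Lambda^2/\sqrt\Delta+\Lambda^4/\Delta)$. Altogether
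\[
|\phi(g)|^2\ll(\Delta\Lambda)^\eps m\Bigl(\frac\Delta\Lambda+\sqrt\Delta+\Lambda^2\Bigr).
\]
Now take $\Lambda$ to be a large multiple of $\Delta^{1/3}(\Delta m)^\eps$.
\end{proof}

\begin{remark}\label{r:cond}
Suppose that $\sum_{\ell\in\mathcal P}|\lambda_\pi(\ell)|\gg\Lambda^{1-\eps}$ for some $\Lambda\asymp\Delta^{1/2}(\Delta m)^\eps$. Then we may take $j=1$, and \eqref{e:j1} gives $\|\phi\|_\infty\ll(\Delta m)^{O(\eps)}\Delta^{1/4}m^{1/2}$. We cannot prove this hypothesis, and it is not used elsewhere.
\end{remark}

\subsection{The endgame}

\begin{proof}[Proof of Theorem \ref{t:moment}]
Replacing $\O$ by the suborder $\O_{L'}$ of Proposition \ref{p:adapted}(2) can only increase $a_\pi(g)$. For this order $Q\asymp\Delta\asymp V$. Apply the second bound of Proposition \ref{p:moment}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $\pi$ is one-dimensional, then $|\phi|$ is constant. So let $\pi\in\Pi$ and $\|\phi\|_2=1$.

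Suppose first that $\rho$ is a character. By Proposition \ref{p:adapted}(1), $\phi$ is an eigenvector for an adapted pair with $Q\le\Delta\ll V$. The first bound of Proposition \ref{p:moment} gives
\[
|\phi(g)|^2\le a_\pi(g)\le a_\pi(g')+O(V^{1/2+\eps})
\]
for all $g,g'$. The mean of $a_\pi(g')$ over $[G]$ is $m_\pi$, which is $\ll V^{1/2+\eps}$ by Lemma \ref{l:mult}. Hence
\begin{equation}\label{e:char}
\|\phi\|_\infty\ll V^{1/4+\eps}.
\end{equation}

In general, take $L$ as in \eqref{e:LO}. Decompose the space of $\rho$ into orthogonal irreducible representations of $K_{\O_L}$, and decompose $\phi$ accordingly. By the Cauchy--Schwarz inequality, it suffices to treat a form that generates an irreducible representation $\otimes_p\rho_p$ of $K_{\O_L}$, of dimension $m$ say. Proposition \ref{p:ampl} gives the bound $(Vm)^\eps V^{1/3}m^{1/2}$.

For the other bound, apply Lemma \ref{l:depth} to each $\rho_p$, and let $r$ be the product of the resulting prime powers. We lose an absolute constant for each prime dividing $r$, so $r\ll m^{1+\eps}$. The form $\phi$ transforms by a character of $K_{\O_{rL}}$, and the order $\O_{rL}$ has reduced discriminant $8r^3V$. By \eqref{e:char},
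\[
\|\phi\|_\infty\ll(r^3V)^{1/4+\eps}\ll(Vm)^{O(\eps)}(Vm)^{1/4}m^{1/2}.\qedhere
\]
\end{proof}

\end{document}
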